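\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{a4wide}
\usepackage{amssymb}
\usepackage{enumitem}

\newcommand\R{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\C{\mathcal{C}}
\newcommand\Er{\mathcal{E}}
\newcommand\G{\mathcal{G}}
\newcommand\HH{\mathbb{H}}
\newcommand\LL{\mathcal{L}}
\newcommand\NN{\mathcal{N}}
\newcommand\OO{\mathcal{O}}
\newcommand\RR{\mathcal{R}}
\newcommand\T{\mathcal{T}}
\newcommand\X{\mathcal{X}}
\newcommand\Y{\mathcal{Y}}
\newcommand\Hop{\mathsf{H}}
\newcommand\e{\varepsilon}
\newcommand\la{\lambda}
\newcommand\pa{\partial}
\renewcommand\leq{\leqslant}
\renewcommand\geq{\geqslant}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand\be{\begin{equation}}
\newcommand\ee{\end{equation}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
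\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Collapse for the electrostatic Zakharov system]{Construction of collapsing solutions for the \\ electrostatic and vectorial Zakharov systems \\ in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct smooth finite energy solutions which blow up in finite time for Zakharov's original model of Langmuir collapse in $\R^3$,
\[
\Delta(i\pa_t\psi+\Delta\psi)=\dv(n\nabla\psi),\qquad \pa_t^2n-\Delta n=\Delta|\nabla\psi|^2,
\]
and for the vectorial Zakharov system with any dispersion ratio $\alpha>1$. The mass of the electric field $E$ can take any positive value. All of it concentrates on a circle as $t\downarrow0$, and $\|\nabla E(t)\|_{L^2}\sim Ct^{-1}$. As in the multi-bubble construction of Combet and Martel~\cite{CM}, the building block is an exact blow up solution, and the interactions carried by power-like tails are included in the ansatz. Here they are needed to all orders, and we obtain them from a single fixed point argument.
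\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}

We study the vectorial Zakharov system
\be\label{Za}
\left\{
\begin{aligned}
&i\pa_tE+\nabla\dv E-\alpha\curl\curl E=nE,\\
&\pa_t^2n-\Delta n=\Delta|E|^2,
\end{aligned}
\right.\qquad x\in\R^3.
\ee
Here $E(t,x)\in\CC^3$ is the envelope of the electric field in a plasma, and $n(t,x)\in\R$ is the fluctuation of the ion density. The parameter $\alpha$ compares the speed of light with the thermal speed of the electrons, and it is very large in applications. The limit $\alpha=\infty$ is the \emph{electrostatic} system
\be\label{Zinf}
\dv(i\pa_tE+\Delta E-nE)=0,\qquad \curl E=0,\qquad \pa_t^2n-\Delta n=\Delta|E|^2.
\ee
This is the model for which Zakharov~\cite{Z} predicted in 1972 that Langmuir waves collapse in finite time. To treat both systems together, we set
\[
A=-\alpha\Delta+(\alpha-1)\nabla\dv,\ \ \Pi=\mathrm{Id}\quad\text{if }\alpha<\infty,\qquad
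A=-\Delta,\ \ \Pi=\nabla\Delta^{-1}\dv\quad\text{if }\alpha=\infty.
\]
Then \eqref{Za} and \eqref{Zinf} read
\be\label{Z}
i\pa_tE=AE+\Pi(nE),\qquad \Pi E=E,\qquad \pa_t^2n-\Delta n=\Delta|E|^2 .
\ee
For the local Cauchy theory, which we shall not use, see~\cite{Bi,SS}. The mass $\|E\|_{L^2}^2$ and the energy
\[
\int AE\cdot\bar E+\int n|E|^2+\frac12\|n\|_{L^2}^2+\frac12\|\pa_tn\|_{\dot H^{-1}}^2
\]
are conserved. Since $(\bar E,n)(-t)$ is a solution whenever $(E,n)(t)$ is one, we place the singularity at $t\downarrow0$.

Our solutions concentrate on the circle $\Gamma=\{\varrho=\varrho_0,\ x_3=0\}$, where $\varrho=(x_1^2+x_2^2)^{1/2}$ and $\varrho_0>0$. Let $X=(\varrho-\varrho_0,x_3)\in\R^2$, and fix a real function $\chi\in\C_c^\infty(\{|X|<\varrho_0/2\})$ equal to $1$ near $0$. For a parameter $a>0$, let $\la=\la(t)=at$. We lift a function $g$ on $\R^2$ to $\R^3$ by
\be\label{lift}
(Ig)(t,x)=\chi(X)\,g(X/\la).
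\ee
A planar vector field $g=(g_1,g_2)$ is lifted to $Ig=(Ig_1)e_\varrho+(Ig_2)e_3$. The cross section of the singularity is described by a solution $(F,N)$ of
\be\label{profile}
\Delta F=(1+N)F,\qquad a^2(D+2)(D+3)N-\Delta N=\Delta|F|^2,\qquad y\in\R^2,\quad D=y\cdot\nabla,
\ee
where $F$ is a nonzero, exponentially decaying gradient field. It is constructed for small $a$ in Proposition~\ref{pr:profile}.

\begin{theorem}\label{thm:main}
Let $1<\alpha\leq\infty$. There exists $a_0>0$ such that the following holds for all $a\in(0,a_0)$ and all $\varrho_0>0$. There exist $T_0>0$, a smooth real function $\theta$, and a solution $(E,n)\in\C^\infty((0,T_0],H^\infty(\R^3))$ of~\eqref{Z}, with $\pa_tn(t)\in\dot H^{-1}$, such that for all $k\geq0$ and $t\in(0,T_0]$,
\be\label{main}
\big\|\nabla^k\big(E(t)-e^{i\theta(t)}\la^{-1}IF\big)\big\|_{L^2}
+t\,\big\|\nabla^k\big(n(t)-\la^{-2}IN\big)\big\|_{L^2}\leq C_k\,t^{\frac34-k}.
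\ee
Its mass is $\|E(t)\|_{L^2}^2=2\pi\varrho_0\|F\|_{L^2(\R^2)}^2$. As $t\downarrow0$, the quantities
\[
t\|\nabla E(t)\|_{L^2},\qquad t\|E(t)\|_{L^\infty},\qquad t\|n(t)\|_{L^2}
\]
have finite positive limits, and $|E(t)|^2dx$ converges weakly to $\|F\|_{L^2}^2$ times the arclength measure of~$\Gamma$.
\end{theorem}

Since $\varrho_0$ is free, both systems have smooth finite energy blow up solutions of every positive mass. To our knowledge, no finite time blow up solution was known in dimension three for~\eqref{Zinf}, nor for~\eqref{Za} with large $\alpha$.

The theorem settles the existence of collapse, but it does not describe the generic scenario. Numerical simulations~\cite{PSSW} indicate an anisotropic collapse at a point, on the scale $t^{2/3}$. We do not construct such solutions, and we make no claim about the stability of ours.

\subsection{Previous results on blow up for Zakharov systems}

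Most of the literature concerns the \emph{scalar} model, in which the first equation is replaced by $i\pa_tu+\Delta u=nu$. It is the restriction of~\eqref{Za} with $\alpha=1$ to fields of constant direction. There is no such reduction for $\alpha>1$. For $\alpha=\infty$, a curl-free $L^2$ field of constant direction is even identically zero.

For the scalar model in dimension two, Glangetas and Merle~\cite{GM} constructed self-similar solutions from the scalar version of~\eqref{profile}. Kishimoto and Maeda~\cite{KM} transplanted these solutions to the torus, and Ghoul, Liu and Masmoudi~\cite{GLM} proved their asymptotic stability for small values of the parameter. In dimension four, blow up solutions were constructed by Krieger and Schmid~\cite{KS}. Merle~\cite{Me96} proved that radial solutions with negative energy blow up in finite or infinite time in dimensions two and three.

The closest results to ours are two recent works on the three-dimensional scalar problem. Yin~\cite{Y} constructed smooth radial solutions which collapse at a point on the scale $t^{2/3}$, and Liu~\cite{Li} proved that radial solutions with negative energy blow up in finite time. For the vectorial system, the survey of Cher, Czubak and Sulem~\cite{CCS} notes that very little is known rigorously beyond local well-posedness and global existence for small data.

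\subsection{Outline of the proof of Theorem~\ref{thm:main}}

We conclude by compactness as in the construction that Combet and Martel~\cite{CM} developed for the critical gKdV equation, which ours also resembles in its type of building block. They glue exact blow up solutions, and not solitons. These blocks interact through power-like tails, too strongly for the interaction to be left in the error, so it is built into the ansatz. Finitely many unstable directions are then adjusted, and the solution is obtained by compactness from the blow up time. In our setting there is one block in each meridian half-plane.

The block is the planar solution
\[
E=\la^{-1}F(X/\la)\,e^{i\frac{|X|^2}{4t}-\frac i{a^2t}},\qquad n=\la^{-2}N(X/\la).
\]
We need $F$ to be a \emph{simple} eigenfunction of the vectorial operator $A+\Pi N$, for which there is no Perron--Frobenius theorem. We therefore construct in Section~\ref{sec:planar} a profile concentrated on a thin annulus, where simplicity can be checked by hand. It is close to a one-dimensional Langmuir soliton moving inwards at speed $1/\sqrt5$, the speed at which the energy of this soliton vanishes~\cite{GTWH}. Converging solitonic layers were studied formally and numerically in~\cite{DZR}.

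Bending the block along $\Gamma$ creates an error of relative size $t$. Our energy estimate loses an unknown power of $t$, so the ansatz must be corrected to all orders. When $\alpha=\infty$, the corrections of the field are expected to have Coulomb tails. These couple the core with distant parts of $\Gamma$ and with the tails of the density, so a formal expansion in powers of $t$ is no longer triangular.

In Section~\ref{sec:approx}, we avoid expansions altogether. The field oscillates at frequency $t^{-2}$, whereas its envelope varies at frequency $t^{-1}$. We truncate the time derivative of the envelope at the intermediate frequency $t^{-3/2}$. The Schr\"odinger equation then becomes a regular perturbation of an eigenvalue problem, and the coupled system is solved by contraction. The data of the wave equation are chosen so as to cancel its finitely many unstable modes. A regularity argument shows afterwards that the truncation costs only $O(t^\infty)$.

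In Section~\ref{sec:proof}, we remove this last error by compactness. As in Ozawa and Tsutsumi~\cite{OT}, we estimate the time derivative of the field to avoid a loss of derivatives. The spectral gap and a modulation of the phase reduce the singular coefficient in the estimate from $t^{-2}$ to~$t^{-1}$.

\subsection{Previous results for related models}

Constructions by compactness from the singular time go back to Merle~\cite{Me90} for the critical nonlinear Schr\"odinger equation, and to Martel~\cite{Ma} for multi-solitons. Rapha\"el~\cite{R} introduced the idea of producing a supercritical singularity by bending a critical one along a sphere. Blow up on a circle for the cubic Schr\"odinger equation in $\R^3$ was obtained in~\cite{HR,Zw}, and collapsing layers were constructed in~\cite{MRS}.

The reduction used for the profile is of the kind used for elliptic solutions concentrating on spheres~\cite{AMN}. We treat the linearized wave equation in similarity variables as a compact perturbation of the free flow, as in Donninger~\cite{Do}. Approximate eigenstates valid to all orders are classical in linear adiabatic theory~\cite{Ne}; here the potential is itself an unknown.

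\subsection{Notation}

We set $H^\infty=\bigcap_kH^k$, $\T=t\pa_t$ and $Q(z)=\sqrt2/\cosh z$, so that $-Q''+Q=Q^3$. The operators $A$ and $\Pi$ are defined on $\R^2$ by the same formulas as on $\R^3$. On gradient fields, $A=-\Delta$ and $\Pi=\mathrm{Id}$.

A quantity is $O(t^\infty)$ if it is $O(t^p)$ for every $p$. A function is \emph{flat} if all its time derivatives are $O(t^\infty)$ in every $H^k$. In Sections~\ref{sec:profile} and~\ref{sec:kernel}, implicit constants do not depend on $a$. Afterwards $\alpha$, $a$ and $\varrho_0$ are fixed, and constants may depend on them.

\section{The planar bubble}\label{sec:planar}

\subsection{Existence of the profile}\label{sec:profile}

We write $r=|y|$ for $y\in\R^2$.

\begin{proposition}[Annular profile]\label{pr:profile}
For all small $a>0$, there exist $R\in[\frac1{3a},\frac1{2a}]$ and a smooth solution of~\eqref{profile} of the form $F=P(r)y/r$, $N=N(r)$, with $P>0$ on $(0,\infty)$ and
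\be\label{NQ}
\sup_{r>0}|N(r)+Q^2(r-R)|\lesssim a.
\ee
All the derivatives of $F$ decay exponentially, and $|\pa^\gamma N|\leq C_{a,\gamma}(1+r)^{-3-|\gamma|}$ for all $\gamma$.
\end{proposition}

\begin{proof}
\textbf{Reduction to one equation.}
For such functions, \eqref{profile} follows from
\be\label{ode}
P''+\frac{P'}r-\frac P{r^2}=(1+N)P,\qquad (a^2r^2-1)N'+3a^2rN=h',\qquad h=P^2.
\ee
The solution of the second equation which is regular at $r=1/a$ is
\be\label{N1}
\NN[h](r)=\frac1{a(1+ar)^{3/2}}\int_0^1\sqrt{\xi(1+as)}\,h'(s)\,d\xi,\qquad s=\frac1a+\xi\Big(r-\frac1a\Big).
\ee
In particular,
\be\label{Nbound}
|\NN[h](r)|\lesssim a^{-1}(1+ar)^{-1}\|h'\|_{L^\infty}.
\ee
Equivalently,
\begin{align}
\NN[h](r)&=-\frac{h(r)}{1-a^2r^2}+\frac{a^2}{(1-a^2r^2)^{3/2}}\int_r^{1/a}\frac{s\,h(s)}{\sqrt{1-a^2s^2}}\,ds&&\text{for }ar<1,\label{N2}\\
\NN[h](r)&=(a^2r^2-1)^{-3/2}\int_{1/a}^r\sqrt{a^2s^2-1}\,h'(s)\,ds&&\text{for }ar>1.\label{N3}
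\end{align}
Let $v\in[\frac13,\frac12]$, $R=v/a$, $\delta=1-v^2$ and $z=r-R$. Setting $P=(\delta R/r)^{1/2}p(z)$, we have to solve
\be\label{eqp}
-p''+\Big(1+\frac3{4r^2}\Big)p=-\NN\Big[\frac{\delta Rp^2}r\Big]p\qquad\text{for }z>-R.
\ee

\textbf{The Green operator.}
Let $\Y$ be the space of real continuous functions on $\R$ such that $\|f\|_\Y=\sup e^{|z|/2}|f(z)|<\infty$, and let $G=(1-\pa_z^2)^{-1}$ on $\R$. For $f\in\Y$, let $p=G_Rf$ be the bounded solution of $-p''+(1+\frac3{4r^2})p=f$ on $(-R,\infty)$, extended by $0$. It is unique, since no nonzero combination of the homogeneous solutions $\sqrt r\,I_1(r)$ and $\sqrt r\,K_1(r)$ (Bessel functions) is bounded. It is obtained as a limit of solutions of Dirichlet problems on compact intervals.

Suppose that $\|f\|_\Y\leq1$. Comparing with the supersolution $G|f|$, and then with $Ce^{-R/2}r^{5/4}$ on $0<r\leq1$, we get $|p|\lesssim\min(1,r^{5/4})e^{-|z|/2}$. Hence $p\in\C^1(\R)$ and $p=G[\mathbf 1_{r>0}(f-\frac3{4r^2}p)]$. The function in brackets differs from $f$ by $O(a^2)$ in $L^1$. Therefore
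\be\label{green}
|p|\lesssim\min(1,|r|^{5/4})e^{-|z|/2},\qquad |p'|\lesssim e^{-|z|/2},\qquad \|p-Gf\|_{L^\infty}\lesssim a^2.
\ee

\textbf{Expansion of the potential.}
Let $q=(G_Rf_1)(G_Rf_2)$ with $\|f_i\|_\Y\leq1$, and let $h=\delta Rq/r$. We claim that, for $z>-R$,
\be\label{expN}
|\NN[h]+q|\lesssim a,\qquad |\NN[h]+q-a\NN_1[q]|\lesssim a^2(1+|z|),
\ee
where
\[
\NN_1[q]=\Big(\frac1v-\frac{2v}\delta\Big)zq+\frac v\delta\int_z^\infty q.
\]
Indeed, $|q|\lesssim e^{-|z|}$ and $|h|+|h'|\lesssim Re^{-|z|}$ by~\eqref{green}. By~\eqref{Nbound}, up to an error $O(a^{10})$, we may multiply $q$ by a cut-off equal to $1$ for $|z|\leq a^{-1/2}$ and to $0$ for $|z|\geq2a^{-1/2}$. Then $\NN[h]$ vanishes for $z\geq2a^{-1/2}$. For the other values of $z$, we have $0<ar=v+az\leq\frac34$, and \eqref{N2} reads
\[
\NN[h]=-\frac{v\delta\,q(z)}{(v+az)(1-(v+az)^2)}+\frac{av\delta}{(1-(v+az)^2)^{3/2}}\int_z^\infty\frac{q(z')\,dz'}{\sqrt{1-(v+az')^2}}.
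\]
Taylor's formula in $az$ and $az'$ gives~\eqref{expN}.

\textbf{Lyapunov--Schmidt reduction.}
For $f\in\Y$, let $\mathcal K_v(f)$ be the right-hand side of~\eqref{eqp} with $p=G_Rf$, extended by $0$. We look for a fixed point of $\mathcal K_v$. By \eqref{green} and~\eqref{expN}, the difference $\mathcal K_v(f)-(Gf)^3$ is given by a trilinear map on $\Y$ of norm $O(a)$.

For fixed $a$ and $f$, the map $v\mapsto\mathcal K_v(f)\in\Y$ is continuous. Indeed, $G_Rf$ is continuous in $R$ with values in $\C^1_{\mathrm{loc}}$, by Ascoli's theorem and uniqueness, and \eqref{Nbound} controls the region where $z$ is large.

The limit equation $f=(Gf)^3$ has the solution $Q^3$. Its linearization $1-3Q^2G$ is a compact perturbation of the identity on $\Y$. Its kernel is spanned by $(Q^3)'$, and its range is $\Y_0=\{g:\int gQ'=0\}$, which does not contain $(Q^3)'$. By contraction, for small $a$ there exist $g\in\Y_0$ and $c\in\R$, of size $O(a)$ and continuous in $v$, such that $f=Q^3+g$ satisfies
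\[
f-\mathcal K_v(f)=c\,(Q^3)'.
\]
We multiply by $Q'$ and integrate. By \eqref{green} and~\eqref{expN},
\[
c\int(Q^3)'Q'=a\int\NN_1[Q^2]QQ'+O(a^2)=a\,\frac{5v^2-1}{4v\delta}\int Q^4+O(a^2).
\]
Thus $c$ changes sign between $v=\frac13$ and $v=\frac12$. We fix $v$ such that $c=0$. Then $p=G_Rf$ solves~\eqref{eqp}, $p=Q+O(a)$ uniformly, and \eqref{NQ} follows from~\eqref{expN}.

\textbf{Positivity and regularity.}
For small $a$, we have $p>0$ for $|z|\leq2$, and $1+N>0$ for $|z|\geq2$. Since $p$ tends to $0$ at $-R$ and at $+\infty$, the maximum principle gives $p>0$ on $(-R,\infty)$.

By~\eqref{N1}, $N$ is $\C^{j-1}$ on $(0,\infty)$ when $P$ is $\C^j$, and then $P$ is $\C^{j+1}$ by~\eqref{ode}. So both functions are smooth for $r>0$. Near $y=0$, $F$ and $N$ are bounded, so $\Delta F=(1+N)F$ holds across the origin. There, \eqref{N2} shows that $N$ has the same H\"older regularity in $y$ as $|F|^2$. By elliptic regularity, $F$ and $N$ are smooth on $\R^2$. Finally, the decay estimates follow by induction from \eqref{green}, \eqref{N3} and~\eqref{ode}.
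\end{proof}

\subsection{Properties of the linearized operator}\label{sec:kernel}

Let $L=A+1+\Pi N$ act on the space $\Pi L^2(\R^2,\CC^2)$. It is self-adjoint with domain $\Pi H^2$, its essential spectrum is $[1,\infty)$, and $LF=0$.

\begin{lemma}[Kernel of $L$]\label{lem:ker}
Let $1<\alpha\leq\infty$. For all small $a$, we have $\ker L=\CC F$.
\end{lemma}

\begin{proof}
In this proof, $\|\cdot\|$ is the norm of $L^2(\R^2)$ and $\vartheta$ is the polar angle. For scalar functions, we set $q(u)=\int|\nabla u|^2+(1+N)|u|^2$.

\textbf{Scalar estimates.}
Let $u=u(r)e^{im\vartheta}\in H^1$. Since $P>0$ solves~\eqref{ode}, it is the ground state in the sectors $m=\pm1$. Hence $q(u)\geq0$ if $|m|=1$, with equality only when $u(r)\in\CC P$. It follows that $q(u)>0$ if $|m|\geq2$ and $u\neq0$. For $m\in\{0,2\}$, we claim that, as $a\to0$,
\begin{gather}
q(u)\geq(m^2-1-o(1))R^{-2}\|u\|^2,\label{sc1}\\
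\|u\|\leq1\ \text{ and }\ q(u)\to0\quad\Longrightarrow\quad\|\nabla u\|^2-\tfrac13\|u\|^2\to0.\label{sc2}
\end{gather}
Let $\phi=\min(\frac\pi2,e^{(|r-R|-\sqrt R)/8})$, $u_1=u\cos\phi$ and $u_2=u\sin\phi$. Then
\[
|\nabla u|^2=|\nabla u_1|^2+|\nabla u_2|^2-|\phi'|^2|u|^2,\qquad |\phi'|^2\leq\tfrac1{16}\sin^2\phi .
\]
By~\eqref{NQ}, we also have $|N|\sin^2\phi\leq\frac14\sin^2\phi+Ce^{-\sqrt R/8}$. Thus
\be\label{ims}
q(u)\geq q(u_1)+\tfrac12\|u_2\|_{H^1}^2-Ce^{-\sqrt R/8}\|u\|^2 .
\ee
The function $u_1$ is supported in $|r-R|\leq\sqrt R+4$. Comparison with the sector $m=1$ gives $q(u_1)\geq(m^2-1)\|u_1/r\|^2$, and \eqref{sc1} follows.

Under the assumptions of~\eqref{sc2}, the same inequalities give $\|u_2\|_{H^1}\to0$ and $q(u_1)\to0$. By~\eqref{NQ}, the function $g(z)=\sqrt{2\pi r}\,u_1(r)$ then satisfies $\int|g'|^2+(1-Q^2)|g|^2\to0$. This form is nonnegative, vanishes on $Q$, and is coercive on the orthogonal complement of $Q$. So the distance in $H^1(\R)$ from $g$ to $\CC Q$ tends to $0$. Since $\int(Q')^2=\frac13\int Q^2$, we obtain~\eqref{sc2}.

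\textbf{The vectorial form.}
For $W=(W_1,W_2)$ in the domain of $L$, let $W_\pm=(W_1\pm iW_2)/\sqrt2$. Then
\be\label{form}
\int LW\cdot\bar W=q(W_+)+q(W_-)+(\alpha-1)\|\curl W\|^2 .
\ee
If $\alpha=\infty$, then $\curl W=0$ and the last term is omitted. The identity $\sqrt2(\pa_1\mp i\pa_2)W_\pm=\dv W\pm i\curl W$ and Plancherel's formula give
\be\label{pm}
\big|\|\nabla W_+\|-\|\nabla W_-\|\big|\leq\sqrt2\,\|\curl W\|.
\ee
Since $L$ commutes with rotations, its kernel is spanned by fields with $W_\pm=f_\pm(r)e^{i(\ell\pm1)\vartheta}$ for some integer $\ell$. By complex conjugation, we may assume that $\ell\geq0$. Let $W\in\ker L$ be such a field.

If $\ell\neq1$, all the terms in~\eqref{form} are nonnegative, so they vanish. For $\ell\geq2$, this gives $W_+=0$, and then $W_-=0$ by~\eqref{pm}. For $\ell=0$, it gives $W=c_1F+c_2F^\perp$, and $c_2=0$ because $\curl W=0$.

Finally, suppose that there is such a field with $\ell=1$ and $\|W\|=1$ for a sequence $a\to0$. By~\eqref{sc1}, each term on the right-hand side of~\eqref{form} tends to $0$. By \eqref{pm} and~\eqref{sc2}, $\|W_+\|^2$ and $\|W_-\|^2$ both tend to $\frac12$. Then \eqref{form} and \eqref{sc1} give $0\geq(\frac32-\frac12-o(1))R^{-2}$, a contradiction.
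\end{proof}

From now on, $a$ is fixed so small that Proposition~\ref{pr:profile} and Lemma~\ref{lem:ker} hold.

\subsection{The linearized wave flow}

For real $g\in H^1(\R^2)$, Lemma~\ref{lem:ker} gives a unique solution $(W,\beta)\in\Pi H^2\times\CC$ of
\be\label{resp}
LW+\beta F=-\Pi(gF),\qquad\int W\cdot F=0,
\ee
and this solution is real. We set $Bg=2\Delta(F\cdot W)$. Since $\|Bg\|_{L^2}\lesssim\|gF\|_{L^2}$, the operator $B:H^1\to L^2$ is compact.

For functions $g(t,y)$, let
\[
\T_y=t\pa_t-D,\qquad \square_y=a^2(\T_y-2)(\T_y-3)-\Delta_y .
\]
If $\eta(t,X)=\la^{-2}g(t,X/\la)$, then $\square_yg=\la^4(\pa_t^2-\Delta_X)\eta$.

\begin{lemma}[Control of the unstable modes]\label{lem:dich}
There exist $\sigma\in(\frac34,1)$ and $C>0$ such that, for every $T\in(0,1]$, there is a linear map $f\mapsto g$ with the following property. If $f\in\C((0,T],L^2)$ is real and $\|f(t)\|_{L^2}\leq t^\sigma$, then $(g,\T_yg)\in\C((0,T],H^1\times L^2)$ is real,
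\[
\square_yg-Bg=f,\qquad\|g(t)\|_{H^1}+\|\T_yg(t)\|_{L^2}\leq Ct^\sigma,
\]
and $g(T)$ and $\T_yg(T)$ belong to $\C_c^\infty(\R^2)$.
\end{lemma}

\begin{proof}
Let $\tau=-\log t$ and $Z=(g,(\T_y-2)g)\in H^1\times L^2$. The equation $\square_yg=0$ is autonomous in $\tau$, and it defines a strongly continuous semigroup $e^{\tau\G_0}$. In terms of the free wave~$\eta$,
\be\label{equiv}
\|Z\|_{H^1\times L^2}\approx t\|\eta\|_{L^2}+t^2\|(\pa_t\eta,\nabla\eta)\|_{L^2}.
\ee
The last norm is conserved, and $\|\eta(t)\|_{L^2}\leq\|\eta(t')\|_{L^2}+t'\|(\pa_t\eta,\nabla\eta)\|_{L^2}$ for $t\leq t'$. Hence $\|e^{\tau\G_0}\|\lesssim e^{-\tau}$ for $\tau\geq0$.

The equation of the lemma reads $\pa_\tau Z=\G Z+\mathbf f$, where $\mathbf f=-a^{-2}(0,f)$ and $\G-\G_0$ is compact. By Duhamel's formula, $e^\G-e^{\G_0}$ is compact. So the spectrum of $e^\G$ in $\{|\zeta|>e^{-1}\}$ consists of isolated eigenvalues of finite multiplicity. We choose $\sigma\in(\frac34,1)$ such that none of them has modulus $e^{-\sigma}$.

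Let $\pi_u$ be the spectral projection of $e^\G$ associated with $\{|\zeta|>e^{-\sigma}\}$. It is real, it has finite rank, and it commutes with the semigroup. For some $\kappa>0$ and all $\tau\geq0$,
\[
\|e^{\tau\G}(1-\pi_u)\|\lesssim e^{-(\sigma+\kappa)\tau},\qquad\|e^{-\tau\G}\pi_u\|\lesssim e^{(\sigma-\kappa)\tau}.
\]
By density, there is a finite dimensional space $Y\subset\C_c^\infty\times\C_c^\infty$ which $\pi_u$ maps isomorphically onto its range. Let $\tau_0=-\log T$. We take the solution with data $Z(\tau_0)\in Y$ determined by
\[
\pi_uZ(\tau_0)=-\int_{\tau_0}^\infty e^{(\tau_0-s)\G}\pi_u\mathbf f(s)\,ds.
\]
Then the same formula holds with any $\tau\geq\tau_0$ in place of $\tau_0$. This gives $\|\pi_uZ(\tau)\|\lesssim e^{-\sigma\tau}$ and $\|Z(\tau_0)\|\lesssim e^{-\sigma\tau_0}$. Duhamel's formula from $\tau_0$ gives $\|(1-\pi_u)Z(\tau)\|\lesssim e^{-\sigma\tau}$. The constants do not depend on $\tau_0$.
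\end{proof}

\section{The approximate solution}\label{sec:approx}

\subsection{Rescaled variables}

From now on, all functions on $\R^3$ are invariant, and all vector fields are equivariant, under the orthogonal transformations which fix $e_3$. Such fields have components along $e_\varrho$ and $e_3$ only. These classes are preserved by $A$ and $\Pi$. We denote by $\HH^k$ the space of such fields $W\in H^k$ with $\Pi W=W$.

We use the time-dependent norms and scalar product
\[
\|f\|_k=\la^{-1}\|(1-\la^2\Delta)^{k/2}f\|_{L^2(\R^3)},\qquad\langle f,g\rangle=\la^{-2}\int_{\R^3}f\cdot\bar g .
\]
The Fourier transform and the Sobolev inequalities in the variable $x/\la$ give, for integers $k\geq0$,
\begin{gather}
\|\Pi f\|_k\leq\|f\|_k,\qquad \|f\|_{k+2}\lesssim\|(\la^2A+1)f\|_k,\label{ell}\\
\|f\|_{L^\infty}\lesssim t^{-\frac12}\|f\|_2,\qquad\|fg\|_k\lesssim t^{-\frac12}\|f\|_k\|g\|_{\max(k,2)}.\label{prod}
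\end{gather}
For $T\leq1$, let $\OO^{j,k}$ be the Banach space of $f\in\C^j((0,T],H^k)$ such that
\[
\sup_{0<t\leq T}\ t^{-\sigma}\sum_{i\leq j}\|\T^if(t)\|_k<\infty ,
\]
and let $\OO^\infty=\bigcap_{j,k}\OO^{j,k}$. For functions of $t$ alone, we use the same notation with absolute values. Since $\sigma>\frac12$, \eqref{prod} shows that $\OO^{j,k}\cdot\OO^{j,\max(k,2)}\subset\OO^{j,k}$.

Let $(Jf)(y)$ be the value of $\chi f$ at $X=\la y$. For vector fields, we take the components along $e_\varrho$ and $e_3$. The operators $I$ and $J$ are bounded between $H^k(\R^2)$ and the norm $\|\cdot\|_k$, uniformly in $t\leq1$. Moreover,
\be\label{comm}
\T Ig=I\T_yg,\qquad \la^2\Delta Ig-I\Delta g=\la\,c_1(x)(\nabla g)(X/\la)+\la^2c_0(x)\,g(X/\la),
\ee
where $c_0$ and $c_1$ are smooth, independent of $t$, and supported where $X\in\operatorname{supp}\chi$.

The wave operator becomes
\[
\square_\la=a^2(\T-2)(\T-3)-\la^2\Delta,\qquad \square_\la\nu=\la^4(\pa_t^2-\Delta)(\la^{-2}\nu).
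\]
Let $[\nu]_k=\|\nu\|_{k+1}+\|\T\nu\|_k$. For $\eta=\la^{-2}\nu$, we have
\[
[\nu]_k\approx t\|\eta\|_{L^2}+\sum_{|\gamma|\leq k}t^{2+|\gamma|}\|\pa^\gamma(\pa_t\eta,\nabla\eta)\|_{L^2}.
\]
The argument given after~\eqref{equiv} and Duhamel's formula thus yield, for $t\leq T$,
\be\label{free}
[\nu(t)]_k\lesssim\frac tT\,[\nu(T)]_k+\int_t^T\frac ts\,\|\square_\la\nu(s)\|_k\,\frac{ds}s .
\ee
Since $\sigma<1$, the integral is $O(t^\sigma)$ when $\square_\la\nu\in\OO^{0,k}$.

We have $F=\nabla\Phi$, where $\Phi(y)=-\int_{|y|}^\infty P$ is smooth and decays exponentially. We define
\[
V_0=\la\nabla(I\Phi),\qquad N_0=IN,\qquad L_t=\la^2A+1+\Pi N_0,\qquad M=2\pi\varrho_0\|F\|_{L^2}^2 .
\]
Then $V_0$ is a real gradient field, and $V_0-IF$ is flat. Multiplication by $\T^jV_0$ or by $\T^jN_0$ is bounded for $\|\cdot\|_k$, uniformly in $t$. The errors of this first ansatz are
\[
\Er_0=\tfrac12(M-\|V_0\|_0^2),\qquad \Er_1=ia\la(\T-1)V_0-L_tV_0,\qquad \Er_2=\la^2\Delta|V_0|^2-\square_\la N_0 .
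\]
Note that $L_tV_0=\Pi[(-\la^2\Delta+1+N_0)V_0]$, and that $D^jF,D^jN\in H^\infty$ for all $j$. Hence \eqref{profile} and \eqref{comm} give
\be\label{err}
|\T^j\Er_0|+\|\T^j\Er_1\|_k+\|\T^j\Er_2\|_k\lesssim t\qquad\text{for all }j,k .
\ee
The goal of this section is to correct the ansatz to all orders.

\begin{proposition}[Approximate solution]\label{pr:approx}
There exist $T>0$ and $W,\nu,\beta\in\OO^\infty$, with $\Pi W=W$, $\nu$ real and $\beta=\beta(t)$, such that
\[
U=\la^{-1}(V_0+W),\qquad n_*=\la^{-2}(N_0+\nu),\qquad\omega=\la^{-2}(1+\re\beta)
\]
satisfy $\|U(t)\|_{L^2}^2=M$ and
\be\label{approx}
i\pa_tU=(A+\omega+\Pi n_*)U+\Er,\qquad\pa_t^2n_*-\Delta n_*=\Delta|U|^2,
\ee
where $\Er$ is flat. Moreover, $\pa_tn_*(T)\in\C_c^\infty(\R^3)$.
\end{proposition}

\subsection{Linear estimates around the circle}

For $(W,\beta)\in\HH^2\times\CC$, let
\[
\LL_t(W,\beta)=\big(L_tW+\beta V_0,\ \langle W,V_0\rangle\big).
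\]
This operator is self-adjoint on $\HH^0\times\CC$, and it commutes with complex conjugation.

\begin{lemma}[Comparison with the planar problem]\label{lem:comp}
The following hold for small $t$.
\begin{enumerate}[label=\emph{(\roman*)}]
\item The operator $\LL_t$ is invertible, and
\be\label{gap0}
\|W\|_2+|\beta|\lesssim\|L_tW+\beta V_0\|_0+|\langle W,V_0\rangle| .
\ee
\item For real $\nu\in H^1$, let $B_t\nu=2\la^2\Delta(V_0\cdot W)$, where $(W,\beta)=\LL_t^{-1}(-\Pi(\nu V_0),0)$. Then
\[
\sup_{\|\nu\|_1\leq1}\|B_t\nu-IBJ\nu\|_0\to0\qquad\text{as }t\downarrow0.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Consider sequences such that $t_l\to0$, $\|W_l\|_2+|\beta_l|+\|\nu_l\|_1\lesssim1$, and
\[
\|L_{t_l}W_l+\beta_lV_0+\Pi(\nu_lV_0)\|_0+|\langle W_l,V_0\rangle|\to0 .
\]
Along a subsequence, $JW_l\rightharpoonup W$ in $H^2(\R^2)$, $J\nu_l\rightharpoonup g$ in $H^1(\R^2)$, and $\beta_l\to\beta$. We claim that $(W,\beta)$ is the solution of~\eqref{resp}.

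If $\alpha=\infty$, the planar curl of $JW_l$ vanishes on any given compact set for large $l$, so $\Pi W=W$. Let $\phi\in\C_c^\infty(\R^2,\CC^2)$. If $\alpha=\infty$, assume moreover that $\phi$ is the gradient of a test function. For large $l$, we have $\Pi I\phi=I\phi$, so the projection disappears when we take the scalar product of the equation with $I\phi$. In the variable $y$, the measure $\la^{-2}dx$ is $2\pi(\varrho_0+\la y_1)dy$, and the coefficients of $\la^2A$ converge locally to those of the planar operator $A$. Therefore
\[
\int_{\R^2}\big((A+1+N)W+\beta F+gF\big)\cdot\bar\phi=0 .
\]
Such fields $\phi$ are dense in $\Pi L^2(\R^2)$. The orthogonality condition passes to the limit because $F$ decays exponentially. The claim follows.

(i) If \eqref{gap0} fails, there are such sequences with $\nu_l=0$ and $\|W_l\|_2+|\beta_l|=1$. By the claim, $W=0$ and $\beta=0$. Since $N$ tends to $0$ at infinity, Rellich's theorem gives $\|N_0W_l\|_0\to0$. Hence $\|(\la^2A+1)W_l\|_0\to0$, which contradicts~\eqref{ell}. Invertibility follows from \eqref{gap0} and self-adjointness.

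(ii) Let $t_l\to0$ and $\|\nu_l\|_1\leq1$, and let $(W_l,\beta_l)$ be the corresponding solutions. By \eqref{gap0} and \eqref{ell}, $\|W_l\|_3$ is bounded. So, along a subsequence, $JW_l\to W$ strongly in $H^2_{\mathrm{loc}}$. By the claim, \eqref{comm} and the exponential decay of $F$, we get $\|B_{t_l}\nu_l-IBg\|_0\to0$. Since $B$ is compact, we also have $BJ\nu_l\to Bg$ in $L^2$. This proves~(ii).
\end{proof}

\begin{lemma}[Right inverse]\label{lem:inv}
For small $T$, there is a linear operator $\RR:\OO^{0,0}\to\OO^{0,1}\cap\OO^{1,0}$, acting on real functions and bounded uniformly in $T$, such that $(\square_\la-B_t)\RR f=f$. The Cauchy data of $\RR f$ at $t=T$ belong to $\C_c^\infty(\R^3)$.
\end{lemma}

\begin{proof}
Given $f\in\OO^{0,0}$, let $\nu_1$ solve $\square_\la\nu_1=f$ with zero data at $T$. Let $g$ be the solution of $\square_yg-Bg=BJ\nu_1$ given by Lemma~\ref{lem:dich}, and set $\nu=\RR_0f=\nu_1+Ig$. By \eqref{free} and Lemma~\ref{lem:dich}, $\RR_0$ is bounded uniformly in $T$, and the data of $\nu$ at $T$ belong to $\C_c^\infty$. We compute
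\[
(\square_\la-B_t)\nu-f=(\square_\la I-I\square_y)g+IB(1-JI)g+(IBJ-B_t)\nu .
\]
In the norm $\|\cdot\|_0$, the first term is $O(t\|g\|_{H^1})$ by~\eqref{comm}. So is the second one, because $(1-JI)g=(1-\chi^2(\la y))g$ and $F$ decays exponentially. The third term is $o(1)\|\nu\|_1$ by Lemma~\ref{lem:comp}. Thus $(\square_\la-B_t)\RR_0-1$ has norm at most $\frac12$ on $\OO^{0,0}$ for small $T$. We set $\RR=\RR_0[(\square_\la-B_t)\RR_0]^{-1}$.
\end{proof}

\subsection{The truncated problem}

We use the following smoothing operator in time, constructed in Appendix~\ref{app}.

\begin{lemma}[Smoothing in time]\label{lem:S}
There is a linear operator $S$, commuting with $\Pi$, with the following properties.
\begin{enumerate}[label=\emph{(\roman*)}]
\item If $f\in\OO^{j,k}$, then $Sf\in\C^\infty((0,T],H^k)$ and, for all $l\geq0$, uniformly in $T\leq1$,
\[
\|\T^lSf(t)\|_k\lesssim t^{\sigma-\frac12\max(l-j,0)}\|f\|_{\OO^{j,k}}.
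\]
\item If $f\in\OO^\infty$, then $Sf-f$ is flat.
\end{enumerate}
\end{lemma}

For $V=V_0+W$ and $\beta(t)\in\CC$, we consider the system
\be\label{trunc}
\left\{
\begin{aligned}
&(L_t+\beta+\Pi\nu)V=ia\la(\T-1)(V_0+SW),\\
&\|V\|_0^2=M,\qquad\im\langle W,V_0\rangle=0,\\
&\square_\la(N_0+\nu)=\la^2\Delta|V|^2 .
\end{aligned}
\right.
\ee
If $S$ were the identity and $\beta$ were real, this would give~\eqref{approx} with $\Er=0$. The system is equivalent to
\begin{align}
\LL_t(W,\beta)&=(-\Pi(\nu V_0),0)+\mathcal F(\nu,W,\beta),\label{t1}\\
\square_\la\nu&=\Er_2+\la^2\Delta(2V_0\cdot\re W+|W|^2),\label{t2}
\end{align}
where
\[
\mathcal F(\nu,W,\beta)=\Big(\Er_1-\beta W-\Pi(\nu W)+ia\la(\T-1)SW,\ \ \Er_0-\tfrac12\|W\|_0^2\Big).
\]

\begin{proof}[Proof of Proposition~\ref{pr:approx}]
\textbf{Existence.}
We work in the closed unit ball of the space of triples $(\nu,W,\beta)$ such that $\nu\in\OO^{0,1}\cap\OO^{1,0}$ is real, $W=\Pi W\in\OO^{0,2}$, and $\beta\in\OO^{0,0}$. To such a triple we associate $(\nu',W',\beta')$, defined by
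\begin{align*}
(W_1,\beta_1)&=\LL_t^{-1}\mathcal F(\nu,W,\beta),\\
\nu'&=\RR\big[\Er_2+\la^2\Delta(2V_0\cdot\re W_1+|W|^2)\big],\\
(W',\beta')&=(W_1,\beta_1)+\LL_t^{-1}(-\Pi(\nu'V_0),0).
\end{align*}
By the definition of $B_t$, a fixed point solves \eqref{t1}--\eqref{t2}.

The operators $\LL_t^{-1}$ and $\RR$ are uniformly bounded. By~\eqref{err}, the image of $0$ has norm $O(T^{1-\sigma})$. By~\eqref{prod}, the quadratic terms have Lipschitz constant $O(T^{\sigma-1/2})$ on the ball. By Lemma~\ref{lem:S}, the linear term $\la(\T-1)SW$ has norm $O(T^{1/2})$. So the map is a contraction of the ball for small $T$.

We also take $T$ so small that, for every triple in the ball, the real linear operator
\be\label{diff}
(\dot W,\dot\beta)\mapsto\LL_t(\dot W,\dot\beta)+\big(\beta\dot W+\dot\beta W+\Pi(\nu\dot W),\ \re\langle\dot W,W\rangle\big)
\ee
is invertible from $\HH^2\times\CC$ to $\HH^0\times\CC$, uniformly for $t\leq T$. This is possible because the added term has norm $O(t^{\sigma-1/2})$. We now fix $T$, and we let $(\nu,W,\beta)$ be the fixed point. No further smallness will be needed.

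\textbf{Regularity in space.}
Assume that $\nu\in\OO^{0,k}$ and $W\in\OO^{0,k+1}$ for some $k\geq1$. This holds for $k=1$. By \eqref{t1}, \eqref{prod} and Lemma~\ref{lem:S}, we have $(\la^2A+1)W\in\OO^{0,k}$. So $W\in\OO^{0,k+2}$ by~\eqref{ell}, and the right-hand side of~\eqref{t2} belongs to $\OO^{0,k}$. The data of $\nu$ at $T$ are in $\C_c^\infty$, so \eqref{free} gives $\nu\in\OO^{0,k+1}\cap\OO^{1,k}$. By induction, the following property holds for $j=0$:
\be\label{Hj}
W\in\OO^{j,k},\qquad\nu\in\OO^{j+1,k},\qquad\beta\in\OO^{j,0}\qquad\text{for all }k.
\ee

\textbf{Regularity in time.}
Assume \eqref{Hj} for some $j$. By Lemma~\ref{lem:S}~(i), used with $l\leq j+2$, the function $\Xi=\la(\T-1)SW$ belongs to $\OO^{j+1,k}$ for all $k$.

We regard $\nu$ and $\Xi$ as given. Then \eqref{t1} is, for each $t$, a quadratic equation for $(W,\beta)(t)\in\HH^2\times\CC$. Its coefficients are $\C^{j+1}$ in $t$, and its differential is~\eqref{diff}. By the implicit function theorem, $(W,\beta)$ is of class $\C^{j+1}$.

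We now apply $\T^{j+1}$ to~\eqref{t1}. By \eqref{err}, \eqref{Hj} and \eqref{prod}, the image of $\T^{j+1}(W,\beta)$ under~\eqref{diff} belongs to $\OO^{0,k}$ for all $k$. Hence $\T^{j+1}W\in\OO^{0,2}$ and $\T^{j+1}\beta\in\OO^{0,0}$. Repeated use of~\eqref{ell} then gives $\T^{j+1}W\in\OO^{0,k}$ for all $k$. Finally, \eqref{t2} gives $\T^2\nu\in\OO^{j,k}$ for all $k$. So \eqref{Hj} holds for $j+1$, and $W,\nu,\beta\in\OO^\infty$.

\textbf{Conclusion.}
By \eqref{trunc} and Lemma~\ref{lem:S}~(ii), the function
\[
\tilde\Er=(L_t+\beta+\Pi\nu)V-ia\la(\T-1)V=ia\la(\T-1)(SW-W)
\]
is flat. We have $2\re\langle(\T-1)V,V\rangle=\T(\|V\|_0^2)=0$, and $L_t+\Pi\nu$ is symmetric. Therefore $M\im\beta=\im\langle\tilde\Er,V\rangle$, and $\im\beta$ is flat as well. Since $\la^3\pa_tU=a\la(\T-1)V$, we obtain~\eqref{approx} with $\Er=\la^{-3}(i(\im\beta)V-\tilde\Er)$. The last statement of the proposition follows from Lemma~\ref{lem:inv}.
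\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

In this section, $\|\cdot\|$ and $(\cdot,\cdot)$ denote the norm and the scalar product of $L^2(\R^3)$. We set $\Hop=A+\omega+\Pi n_*$, and we look for a solution of~\eqref{Z} of the form
\be\label{decomp}
E=e^{i\theta}(U+w),\qquad n=n_*+\eta,\qquad\dot\theta=\omega-b,\qquad b=\frac1M\int\eta|U|^2 .
\ee
By~\eqref{approx}, the system for $(w,\eta)$ is
\be\label{rem}
\left\{
\begin{aligned}
&i\pa_tw=\Hop w+\Pi[(\eta-b)(U+w)]-\Er,\qquad \Pi w=w,\\
&\pa_t^2\eta-\Delta\eta=\Delta\big(2\re(U\cdot\bar w)+|w|^2\big).
\end{aligned}
\right.
\ee
The theorem will follow from the next result.

\begin{proposition}\label{pr:rem}
There exist $T_0\in(0,T]$ and a flat solution $(w,\eta)\in\C^\infty((0,T_0],H^\infty)$ of~\eqref{rem}.
\end{proposition}

\subsection{The bootstrap setting}

By Proposition~\ref{pr:approx} and~\eqref{prod}, for all $j,k\geq0$,
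\be\label{bounds}
\|\pa_t^j\nabla^kU\|_{L^\infty}\lesssim t^{-1-j-k},\qquad\|\pa_t^jU\|\lesssim t^{-j},\qquad\|\pa_t^jn_*\|_{L^\infty}+|\pa_t^j\omega|\lesssim t^{-2-j}.
\ee
Moreover, $\la^2\Hop-L_t=\re\beta+\Pi\nu$, and $|\beta|+\|\nu\|_{L^\infty}+\|W\|_0\to0$ as $t\downarrow0$. Applying \eqref{gap0} to the pair $(\la w,0)$, we get, for small $t$ and all $w\in\HH^2$,
\be\label{gap}
\|w\|_*:=\|\Delta w\|+t^{-2}\|w\|\lesssim\|\Hop w\|+t^{-2}|(w,U)| .
\ee
Note that $\|w\|_{L^\infty}+\|w\|_{H^2}+t^{-1}\|\nabla w\|\lesssim\|w\|_*$.

Let $\e>0$ be small, and let $K_\e$ be the Fourier projection onto $\{|\xi|\leq1/\e\}$. Let $\Er_\e=\chi_1(t/\e)\Er$, where $\chi_1$ is smooth with values in $[0,1]$, vanishes on $[0,1]$, and equals $1$ on $[2,\infty)$. The functions $\Er_\e$ are flat uniformly in $\e$. We consider the system
\be\label{reg}
\left\{
\begin{aligned}
&i\pa_tw=\Hop w+\Pi[(\eta-b)(U+w)]-\Er_\e,\\
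&\pa_t^2\eta-\Delta\eta=K_\e\Delta\big(2\re(U\cdot\bar w)+|w|^2\big),
\end{aligned}
\right.\qquad w=0,\ \eta=0\quad\text{for }t\leq\e,
\ee
with $b$ as in~\eqref{decomp}. Thanks to $K_\e$, this is a semilinear system without loss of derivatives in $\HH^k\times H^k\times H^{k-1}$, for every $k\geq2$. It has a smooth local solution, and $\eta$ has bounded spectrum. This solution can be continued as long as $\|w\|_{H^2}+\|\eta\|+\|\pa_t\eta\|$ stays bounded.

We introduce
\[
\X(t)=\|\pa_tw\|+\|(\pa_t\eta,\nabla\eta)\|+t^{-1}\|\eta\|+t^{-2}|(w,U)|,
\]
and we work under the bootstrap assumption
\be\label{BS}
\X(t)\leq t\qquad\text{on }(0,T^*],\qquad T^*\leq T_0 .
\ee
Here $T_0$ is small and will be fixed below. All constants, including those in $O(t^\infty)$, are independent of $\e$ and $T^*$.

\subsection{Energy estimates}

\begin{lemma}\label{lem:energy}
If $T_0$ is small and \eqref{BS} holds, then $\X+\|w\|_*=O(t^\infty)$ on $(0,T^*]$.
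\end{lemma}

\begin{proof}
\textbf{Control of $w$.}
By~\eqref{bounds}, $|b|\lesssim\X$ and $|\dot b|\lesssim t^{-1}\X$. The first equation of~\eqref{reg} gives $\|\Hop w\|\lesssim\X+\X\|w\|_*+\|\Er\|$. By \eqref{gap} and~\eqref{BS}, for small $T_0$,
\be\label{wstar}
\|w\|_*\lesssim\X+\|\Er\|\lesssim t.
\ee

\textbf{Control of $\pa_tw$.}
We differentiate the first equation in time:
\[
\big(i\pa_t-\Hop-\Pi(\eta-b)\big)\pa_tw
=\Pi\big[(\pa_tn_*+\dot\omega)w+(\pa_t\eta-\dot b)(U+w)+(\eta-b)\pa_tU\big]-\pa_t\Er_\e .
\]
The operator $\Hop+\Pi(\eta-b)$ is symmetric on $\HH^0$. So, by \eqref{bounds} and~\eqref{wstar},
\[
\frac d{dt}\|\pa_tw\|\lesssim t^{-3}\|w\|+t^{-1}\|\pa_t\eta\|+|\dot b|+t^{-2}\|\eta\|+t^{-1}|b|+O(t^\infty)\lesssim t^{-1}\X+O(t^\infty).
\]

\textbf{Control of $\eta$.}
The energy estimate for the wave equation gives
\[
\frac d{dt}\|(\pa_t\eta,\nabla\eta)\|\lesssim t^{-1}\|w\|_*+\|w\|_*^2\lesssim t^{-1}\X+O(t^\infty).
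\]
Moreover, $\frac d{dt}(t^{-1}\|\eta\|)\leq t^{-1}\X$.

\textbf{Control of $(w,U)$.}
By the choice of $b$, we have $((\eta-b)U,U)=0$. Using \eqref{approx} and the symmetry of $\Hop$, we find
\[
i\frac d{dt}(w,U)=((\eta-b)w,U)-(\Er_\e,U)-(w,\Er).
\]
Hence $\frac d{dt}(t^{-2}|(w,U)|)\lesssim\X\|w\|_*+O(t^\infty)$.

\textbf{Conclusion.}
Summing these inequalities, we obtain a constant $C_0$ such that, for every~$p$,
\be\label{gron}
\X(t)\leq C_0\int_0^t\X(s)\,\frac{ds}s+C_p't^p .
\ee
Since $\X$ vanishes near $0$, the number $m_p=\sup_{t\leq T^*}t^{-p}\X(t)$ is finite. By~\eqref{gron}, $m_p\leq C_0m_p/p+C_p'$. Thus $m_p\leq2C_p'$ for all $p\geq2C_0$. The bound on $\|w\|_*$ follows from~\eqref{wstar}.
\end{proof}

In particular, $\X\lesssim t^2$. We fix $T_0$, independently of $\e$, so small that this strictly improves~\eqref{BS}. By continuity, the solution of~\eqref{reg} exists on $(0,T_0]$ and satisfies the conclusion of Lemma~\ref{lem:energy} there.

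\subsection{Higher order estimates}

\begin{lemma}\label{lem:high}
For all $j\geq0$, on $(0,T_0]$,
\[
\|\pa_t^jw\|_{H^2}+\X_j=O(t^\infty),\qquad\text{where }\ \X_j=\|\pa_t^{j+1}w\|+\|\pa_t^j(\pa_t\eta,\nabla\eta)\| .
\]
\end{lemma}

\begin{proof}
The case $j=0$ is Lemma~\ref{lem:energy}. Let $j\geq1$, and assume the result for smaller indices. Then $\|\pa_t^iw\|$, $\|\pa_t^i\eta\|$ and $|\pa_t^ib|$ are $O(t^\infty)$ for $i\leq j$.

We apply $\pa_t^j$ to the first equation of~\eqref{reg}. Estimating products in $L^2\times L^\infty$, we get
\[
\|\pa_t^jw\|_{H^2}\lesssim\X_j+\|\eta\|\,\|\pa_t^jw\|_{L^\infty}+O(t^\infty).
\]
Since $\|f\|_{L^\infty}\lesssim\|f\|^{1/4}\|f\|_{H^2}^{3/4}$, Young's inequality gives
\be\label{wj}
\|\pa_t^jw\|_*\lesssim\X_j+O(t^\infty).
\ee

Next, we apply $\pa_t^{j+1}$ to the first equation. Up to terms which are $O(t^\infty)$ in $L^2$,
\[
\big(i\pa_t-\Hop-\Pi(\eta-b)\big)\pa_t^{j+1}w=\Pi\big[\big(\pa_t^{j+1}(\eta-b)\big)(U+w)+(j+1)\,\pa_t\eta\,\pa_t^jw\big].
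\]
We have $|\pa_t^{j+1}b|\lesssim t^{-1}\X_j+O(t^\infty)$. By~\eqref{wj}, the norm of the right-hand side is thus at most $Ct^{-1}\X_j+O(t^\infty)$.

Finally, we apply $\pa_t^j$ to the wave equation. The norm of its right-hand side is at most $Ct^{-1}\|\pa_t^jw\|_*+O(t^\infty)$. Hence $\X_j$ satisfies an inequality of the form~\eqref{gron}, with constants depending on $j$. We conclude as in Lemma~\ref{lem:energy}.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition~\ref{pr:rem}]
Let $(w_\e,\eta_\e)$ be the solution of~\eqref{reg}. By Lemmas~\ref{lem:energy} and~\ref{lem:high}, all its time derivatives are $O(t^\infty)$ in $H^2\times H^1$, uniformly in $\e$. By Ascoli's theorem, along a sequence $\e\to0$, all these derivatives converge for each $t$, weakly in $H^2\times H^1$ and strongly in $L^2_{\mathrm{loc}}$. The products in~\eqref{reg} then converge weakly in $L^2$. Since $\Pi$ is weakly continuous and $K_\e$ tends strongly to the identity, the limit $(w,\eta)$ solves~\eqref{rem}. It satisfies the same bounds.

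Suppose that all the time derivatives of $(w,\eta)$ are $O(t^\infty)$ in $H^{k+1}\times H^k$, for some $k\geq1$. By~\eqref{rem}, the same is true of $(Aw,\Delta\eta)$ in $H^k\times H^{k-1}$, and hence of $(w,\eta)$ in $H^{k+2}\times H^{k+1}$. By induction, $(w,\eta)$ is smooth and flat.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We define $(E,n)$ by~\eqref{decomp}, with $(w,\eta)$ given by Proposition~\ref{pr:rem}. This is a smooth solution of~\eqref{Z} on $(0,T_0]$. The functions
\[
\la e^{-i\theta}E-IF-W\qquad\text{and}\qquad\la^2n-IN-\nu
\]
are flat. Since $\|W\|_k+\|\nu\|_k\lesssim t^\sigma$ and $\sigma>\frac34$, we obtain~\eqref{main}.

The mass of $E$ is constant and tends to $M$ as $t\downarrow0$, so it is equal to $M$. By \eqref{main}, \eqref{prod} and the formula $\la^{-2}dx=2\pi(\varrho_0+\la y_1)dy$,
\[
\la\|\nabla E\|\to\sqrt{2\pi\varrho_0}\,\|\nabla F\|_{L^2},\qquad
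\la\|E\|_{L^\infty}\to\|F\|_{L^\infty},\qquad
\la\|n\|\to\sqrt{2\pi\varrho_0}\,\|N\|_{L^2}.
\]
The weak limit of $|E|^2dx$ is given by~\eqref{main} with $k=0$.

It remains to check that the energy is finite. We have $\pa_tn_*(T)\in\C_c^\infty(\R^3)\subset\dot H^{-1}$ and $\pa_t^2n_*=\Delta(n_*+|U|^2)$. So $\pa_tn_*(t)\in\dot H^{-1}$ for all $t$. By~\eqref{rem}, $\pa_t\eta$ is the Laplacian of a flat function. Hence $\pa_tn(t)\in\dot H^{-1}$, and the theorem is proved.
\end{proof}

\appendix

\section{}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:S}]
We first construct a Schwartz function $\varphi$, supported in $[0,\infty)$, such that
\be\label{mom}
\int\varphi=1,\qquad\int\zeta^j\varphi(\zeta)\,d\zeta=0\quad\text{for all }j\geq1 .
\ee
We start from the classical identity of Stieltjes, $\int_\R e^{ju-u^2}\sin(2\pi u)\,du=0$ for all integers $j$. For $\zeta>0$, let
\[
\varphi(\zeta)=\frac c\zeta\int_{-\infty}^{\log\zeta}e^{-u^2}\sin(2\pi u)\,du .
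\]
This function and its derivatives decay faster than any power at $0$ and at infinity. Integrating by parts, we see that its moments of order $j\geq1$ vanish, and that $\int\varphi=-c\int ue^{-u^2}\sin(2\pi u)\,du$. The last integral is nonzero, so we can choose $c$ such that \eqref{mom} holds.

We now use the variable $s=t^{-1/2}\geq T^{-1/2}\geq1$, for which $\T=-\frac12s\pa_s$, and we set
\[
(Sf)(s)=\int_0^\infty\varphi(\zeta)f(s+\zeta)\,d\zeta .
\]
The norm $\|\cdot\|_k$ at time $s$ is at most $(1+\zeta)^{2k}$ times the same norm at time $s+\zeta$. Let $f$ belong to the unit ball of $\OO^{j,k}$. Then, in the norm at time $s$,
\be\label{sym}
\|\pa_s^if(s+\zeta)\|_k\lesssim(1+\zeta)^{2k}s^{-2\sigma-i}\qquad\text{for }i\leq j,\ \zeta\geq0 .
\ee
In $\pa_s^lSf$, we put $\min(l,j)$ derivatives on $f$ and the remaining ones on $\varphi$. By~\eqref{sym}, this gives $s^l\|\pa_s^lSf\|_k\lesssim s^{-2\sigma+\max(l-j,0)}$, which proves~(i).

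If $f\in\OO^\infty$, we expand $\pa_s^lf(s+\zeta)$ in $\zeta$ by Taylor's formula, with a remainder of order $p$. By \eqref{mom} and~\eqref{sym}, $\|\pa_s^l(Sf-f)\|_k\lesssim s^{-p}$ for all $k$, $l$ and $p$. This proves~(ii).
\end{proof}

\end{document}
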